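\documentclass[12pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{maintheo}{Main Theorem}
\newtheorem{rmk}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\D}{\Delta}
\newcommand{\Ball}{\mathcal{B}}
\newcommand{\Hole}{\mathcal{H}}
\numberwithin{equation}{section}
\begin{document}
\title{\textbf{THE CLOSING OF A FLATTENED HOLE\\ IN THE POROUS MEDIUM EQUATION}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study how a non-circular hole in the support of a solution of the porous medium equation disappears. From computations and formal asymptotics, Angenent, Aronson, Betel\'u and Lowengrub predicted that an elongated hole closing at time $T$ has axes of order $\sqrt{T-t}$ and $T-t$, whatever the exponent $m>1$. We prove this law for every $m>1$ and every dimension $N\geq2$, for symmetric monotone data which are flattened in one direction, however slightly. At the closing point the rescaled pressure converges to a pair of planar traveling waves, whose slope is the closing speed. In particular radial focusing is nonlinearly unstable.
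\end{abstract}

\section{Introduction}
Consider the porous medium equation
\begin{equation}
\partial_tu=\D u^m,\qquad (z,t)\in\R^N\times(0,\infty),\quad m>1,\ N\geq2,
\tag{PME}\label{PME}
\end{equation}
for a density $u\geq0$. It models gas filtration, heat conduction at high temperature and, for $m=4$, a viscous film spreading under gravity. The pressure $p=\frac m{m-1}u^{m-1}$ solves
$$
\partial_tp=(m-1)p\D p+|\nabla p|^2 .
$$
Diffusion switches off where $u=0$, so an empty region is filled only gradually. The \emph{focusing problem} asks how a bounded empty region, or hole, disappears. It is the basic mechanism by which solutions lose regularity. See \cite{V} for the general theory and \cite{CF,CVW,KKV,LWZ} for the regularity of the free boundary.

The radial case is well understood. Aronson and Graveleau \cite{AG} constructed self-similar solutions whose hole has radius proportional to $(T-t)^\beta$, with an anomalous exponent $\beta=\beta(m,N)<1$. The front reaches the center with infinite speed, and the pressure at that moment is a multiple of $|z|^{2-1/\beta}$, which is not Lipschitz. Angenent and Aronson \cite{AA95} showed that these solutions describe the focusing of radial solutions.

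Much less is known without radial symmetry. The linearization at the radial solutions has unstable modes, which were studied numerically in \cite{BAA} and analytically in \cite{AA01}. The latter paper constructs self-similar holes with $k$-fold symmetry. The simplest perturbation, an elongation of the hole, seems to lead to no self-similar solution at all. Angenent, Aronson, Betel\'u and Lowengrub \cite{AABL} computed elongated plane holes with two axes of symmetry. They observed a major axis of order $\sqrt{T-t}$ and a minor axis of order $T-t$, and they argued formally that these powers are the same for all $m>1$. We know of no proof of this prediction for any $m$.

Write $z=(x,y)\in\R^{N-1}\times\R$ and let $\Hole(t)=\{u(\cdot,t)=0\}$ be the hole. We consider bounded continuous data $u_0\geq0$ such that
\begin{enumerate}
\item[(H1)] $u_0$ is even in each coordinate, and nondecreasing in each coordinate on $[0,\infty)^N$;
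\item[(H2)] $\Hole(0)$ is a compact neighborhood of the origin;
\item[(H3)] for each $i$, the distribution $x_i\partial_yu_0-y\partial_{x_i}u_0$ is nonnegative in $\{x_i>0,y>0\}$ and does not vanish identically.
\end{enumerate}
The last condition says that the level sets of $u_0$ are flattened in the $y$ direction. In the plane they are elongated along the $x$ axis. Let
$$
T=\sup\{t:\ u(0,t)=0\}\in(0,\infty),\qquad b(t)=\max\{y:\ (0,y)\in\Hole(t)\}
$$
be the closing time and the half-width of the hole. Three questions arise. (i) Does a slightly flattened hole become flatter and flatter? (ii) Do its axes follow the predicted laws? (iii) What replaces the self-similar profile at the closing point? The following result answers all three.

\begin{maintheo}\label{main}
Let $m>1$, $N\geq2$ and assume \emph{(H1)--(H3)}. There exist $C,c>0$ such that
\begin{enumerate}
\item for all $t\leq T$ close to $T$,
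$$
\Big\{|x|^2+|y|\leq\frac{T-t}C\Big\}\subset\Hole(t)\subset\Big\{|x|^2+|y|\leq C(T-t)\Big\};
$$
\item $b(t)\sim c\,(T-t)$ as $t\uparrow T$;
\item as $r\to0$, locally uniformly in $\R^N\times(-\infty,0]$,
$$
\frac1r\,p(rz,T+rt)\longrightarrow c\,\big[\,|y|+ct\,\big]^+ .
$$
\end{enumerate}
\end{maintheo}

There is no smallness assumption, and the data need not be smooth or non-degenerate. They may also be as close to radial as we wish.

\begin{cor}
Let $g(|z|)$ satisfy \emph{(H1)--(H2)}. For every $\lambda\in(0,1)$, the conclusions of Main Theorem~\ref{main} hold for $u_0=g\big(\sqrt{\lambda|x|^2+y^2}\big)$.
\end{cor}

Thus an arbitrarily small deformation destroys the Aronson--Graveleau behavior. The closing speed becomes finite, and the pressure grows linearly away from the closing point.

\begin{rmk}
Reflection symmetry alone cannot suffice, as the radial solutions show. Conditions (H1) and (H3) are the meaning we give to ``symmetric and elongated'', and we do not treat data outside this class. We also make no claim on the gradient of the pressure at the rim of the hole, which recedes with unbounded speed.
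\end{rmk}

Our argument has points in common with the work of Monsaingeon, Novikov and Roquejoffre \cite{MNR} on traveling waves in a shear flow. They obtain monotonicity on solutions lifted above a level $\delta>0$, and they show that the transverse oscillations decay. A Lipschitz rescaling then has a planar limit, and the one-dimensional theory yields linear growth with slope equal to the speed. We follow them in using the lifting and a Lipschitz rescaling, here at a singular point rather than at infinity. The decay of the transverse variation has a different cause here, since it is the instability itself. It is seen on the potential
$$
W(z,t)=\int_0^tu^m(z,t')\,dt' .
$$

Section~\ref{sec:delta} establishes monotonicity and introduces $W$. Section~\ref{sec:comp} proves a comparison principle for derivatives of $W$. It adapts a familiar device from the obstacle problem, by which an almost nonnegative derivative is shown to be nonnegative (see \cite{PSU}). The use of infinitesimal symmetries as solutions of the linearized equation goes back, for \eqref{PME}, at least to \cite{CVW}. In Section~\ref{sec:flat} we answer question (i).

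\begin{theo}\label{th:flat}
There exist $\sigma\in(0,1)$ and $C_1,r_2>0$ such that, for each $i$,
$$
0\leq\frac{W_{x_i}}{x_i}\leq C_1|z|^\sigma\,\frac{W_y}y\qquad\text{for }|z|\leq r_2,\ 0\leq t\leq T .
$$
\end{theo}

\noindent All rescalings at the closing point are therefore planar, and this gives

\begin{theo}\label{th:almost}
For every $\nu\in(0,1)$ there is $C_\nu$ such that $p(z,t)\leq C_\nu|z|^{1-\nu}$ for $T/2\leq t\leq T$.
\end{theo}

\noindent Section~\ref{sec:size} upgrades these two estimates to part 1 of Main Theorem~\ref{main}. Parts 2 and 3 are proved in Section~\ref{sec:profile}.

\section{$\delta$-solutions and the potential}\label{sec:delta}
We use the notation
$$
s=T-t,\qquad \gamma=\frac1{m-1},\qquad a=mu^{m-1}=(m-1)p,\qquad D^+=\{u>0,\ t>0\},
$$
so that $m\gamma=1+\gamma$. Balls are denoted by $\Ball_r(z_0)$, or by $\Ball_r$ if $z_0=0$. Constants may depend on $m$, $N$ and $u_0$. We rely on the following classical facts, for which \cite{V} is a general reference.
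\begin{enumerate}
\item[(F1)] The Cauchy problem has a unique bounded weak solution. It is continuous, it is smooth in $D^+$, and the comparison principle holds. Comparison with explicit solutions gives $0<T<\infty$.
\item[(F2)] The function $t\mapsto t\,p(z,t)$ is nondecreasing \cite{BC}. In particular $\Hole(t)$ shrinks with time.
\item[(F3)] Continuous nonnegative weak solutions which are uniformly bounded in $\Ball_r\times(t_1,t_2]$ are uniformly H\"older continuous on compact subsets of this cylinder \cite{DF}.
\item[(F4)] In one dimension, a continuous nonnegative weak solution with $p\leq2$ in $(-1,1)\times(-1,0]$ satisfies $|p_y|\leq C_0(m)$ in $(-\frac12,\frac12)\times(-\frac12,0]$ \cite{A}.
\end{enumerate}

We fix an index $i$ and write $\xi=x_i$. Every statement about $\xi$ holds for each $i$. Set
$$
\D_0=\D,\qquad \D_1=\D+\frac2\xi\partial_\xi,\qquad \D_2=\D+\frac2\xi\partial_\xi+\frac2y\partial_y,\qquad L_j=\partial_t-a\D_j .
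$$
Then $L_0(\xi F)=\xi L_1F$ and $L_0(\xi yF)=\xi yL_2F$. We apply $L_1$ only to functions even in $\xi$, and $L_2$ only to functions even in $\xi$ and in $y$. An even function of one variable is a radial function on $\R^3$, so $\D_j$ is the Laplacian of $\R^{N+2j}$. The weak and strong maximum principles thus hold for $L_j$ in $D^+$, including on the coordinate planes.

\begin{prop}\label{prop:mono}
For all $t\geq0$, $u(\cdot,t)$ satisfies \emph{(H1)} and the inequality in \emph{(H3)}. With $v=u^m$, the functions $v_\xi/\xi$, $v_y/y$ and $(\xi v_y-yv_\xi)/(\xi y)$ are positive in $D^+$.
\end{prop}
\begin{proof}
Let $u^\delta\geq\delta$ be the solution whose datum is $\delta$ plus the convolution of $u_0$ with a radial Gaussian of variance $\delta$. Let $X$ be one of $\partial_\xi$, $\partial_y$, $\xi\partial_y-y\partial_\xi$, and let $\Omega$ be respectively $\{\xi>0\}$, $\{y>0\}$, $\{\xi>0,y>0\}$. The measure $Xu_0$ is odd across the faces of $\Omega$ and nonnegative in $\Omega$. Gaussian convolution commutes with $X$ and preserves both properties. The function $w=Xu^\delta$ solves the uniformly parabolic equation $w_t=\D(m(u^\delta)^{m-1}w)$, grows at most linearly and vanishes on $\partial\Omega$. Hence $w\geq0$ in $\Omega$. By (F1) and (F3), $u^\delta\to u$ locally uniformly, and the first claim follows.

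In $D^+$ we have $v_t=a\D v$, so $L_0(Xv)=\frac{m-1}m\frac{v_t}v\,Xv$. The three quotients are therefore nonnegative solutions of linear parabolic equations. The time sections of $D^+$ increase with $t$. They are connected, being complements of compact star-shaped sets. If a quotient vanishes at a point of $D^+$, the strong maximum principle gives $Xv=0$ in $D^+$ at all earlier times. Then $Xu_0=0$, which contradicts (H2) or (H3).
\end{proof}

Rotating the coordinates $x_i$ to zero one after the other, we obtain
\begin{equation}\label{axis}
u(z,t)\leq u(0,|z|,t).
\end{equation}
The next bound is an elementary case of the Harnack inequality of \cite{AC}.

\begin{lem}\label{lem:univ}
We have $p(z,t)\leq C|z|^2/s$ for $0\leq t<T$.
\end{lem}
\begin{proof}
Let $z\in[0,\infty)^N$ with $u(z,t)>0$. By scaling assume $|z|=1$ and $u(z,t)=1$. Then $u(\cdot,t)\geq1$ on the unit ball centered at $z+(1,\dots,1)$. A Barenblatt solution placed below the indicator function of this ball becomes positive at the origin within a time $C(m,N)$. Hence $s\leq C(m,N)$.
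\end{proof}

Fix $r_0$ with $\overline{\Ball_{r_0}}\subset\Hole(0)$. From now on we work in $\Ball_{r_0}$, where we extend $u$ and $W$ by zero for $t<0$. Integrating \eqref{PME} in time gives
$$
\D W=u,\qquad W_t=u^m=(\D W)^m .
$$
By (F3) and Schauder's estimates, $W$, $\nabla W$ and $D^2W$ are continuous in $(z,t)$. By (F2), $W>0$ exactly where $u>0$. Where $u=0$, the function $W$ has a minimum and $\D W=0$, so $\nabla W=0$ and $D^2W=0$. Define
$$
A=\frac{W_\xi}\xi,\qquad B=\frac{W_y}y,\qquad E=\frac{W_{\xi y}}{\xi y}=\frac{A_y}y=\frac{B_\xi}\xi .
$$
The functions $A$ and $B$ are averages of second derivatives of $W$ along segments. They are thus continuous and vanish where $u=0$. We use $E$ only in $D^+$. Integrating Proposition~\ref{prop:mono} in time, we find $0<A<B$ in $D^+$.

Differentiating $W_t=(\D W)^m$ yields the following relations in $D^+$:
\begin{gather}
L_jW\leq-(m-1)u^m\quad(j=0,1,2),\qquad L_0W_t=L_0W_{z_k}=0,\qquad L_1W_t\leq0,\label{id1}\\
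L_0W_{z_kz_l}=m(m-1)u^{m-2}u_{z_k}u_{z_l},\label{id2}\\
L_1A=L_1(W_y-yA)=0,\qquad L_2A=L_2B=-2aE.\label{id3}
\end{gather}
Here $\xi(W_y-yA)$ is the derivative of $W$ along a rotation.

\begin{rmk}\label{rmk:scale}
For $r,\tau>0$ and $S=(r^2/\tau)^\gamma$, all these equations are invariant under
$$
u\mapsto S^{-1}u(rz,t_*+\tau t),\qquad W\mapsto(r^2S)^{-1}W(rz,t_*+\tau t),
$$
and $A,B$ scale like $u$. If a sequence of rescaled pairs $(u,W)$ is locally bounded, (F3) and Schauder's estimates give a subsequence along which $u$, $W$, $\nabla W$ and $D^2W$ converge locally uniformly. Where the limit density is positive the convergence is smooth. On that set, locally bounded solutions of the rescaled equations $L_0F=0$ also converge smoothly along a subsequence.
\end{rmk}

\section{A comparison principle for the potential}\label{sec:comp}
Call a function \emph{admissible} if it is continuous, smooth in $D^+$ and zero where $u=0$. In the two lemmas of this section the ball is compactly contained in $\Ball_{r_0}$. It is centered at the origin unless $j=0$.

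\begin{lem}\label{lem:comp}
There is $\eta_0=\eta_0(m,N)>0$ with the following property. Let $\psi$ be admissible in $\overline{\Ball_r(z_0)}\times[t_0,t_1)$, with $L_j\psi\leq-\frac{m-1}2u^m$ in $D^+$. Assume that $\psi\leq0$ at time $t_0$ and that
$$
\psi\leq\eta_0\,r^{2+2\gamma}(t_1-t)^{-\gamma}\quad\text{on }\partial\Ball_r(z_0)\times[t_0,t_1).
$$
Then $\psi\leq0$ in $\Ball_{r/2}(z_0)\times[t_0,t_1)$.
\end{lem}
\begin{proof}
Let $q=[2|z-z_0|-r]^+$ and $\phi=\eta_0\,q^{2+2\gamma}(t_1-t)^{-\gamma}$. Then $0\leq\D_j\phi\leq C\eta_0q^{2\gamma}(t_1-t)^{-\gamma}$. By Young's inequality, for $\eta_0$ small,
$$
a\D_j\phi-\frac{m-1}4u^m\leq C(\D_j\phi)^m\leq C\eta_0^m\,q^{2+2\gamma}(t_1-t)^{-1-\gamma}\leq\phi_t .
$$
So $L_j(\psi-\phi)<0$ in $D^+$. On the other hand $\psi\leq\phi$ on the parabolic boundary and where $u=0$. Hence $\psi-\phi$ has no positive maximum on any time interval $[t_0,t_2]$ with $t_2<t_1$.
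\end{proof}

Taking $\psi=W$ gives the usual estimate on the speed of propagation.

\begin{cor}\label{cor:fsp}
There is $c_0>0$ such that the following holds. If $u(\cdot,t_0)=0$ in $\Ball_r(z_0)$ and $(t_1-t_0)\,p\leq c_0r^2$ in $\Ball_r(z_0)\times[t_0,t_1]$, then $u(\cdot,t_1)=0$ in $\Ball_{r/2}(z_0)$.
\end{cor}

\begin{lem}\label{lem:dom}
Let $F,P$ be admissible in $\overline{\Ball_r(z_0)}\times[0,T+1]$. Assume that $P>0$, $L_jP\geq0$ and $L_jF\leq Cu^m$ in $D^+$. Then $F\leq\Lambda P$ in $\Ball_{r/2}(z_0)\times[0,T+1]$ for some $\Lambda$.
\end{lem}
\begin{proof}
Dividing $F$ by a constant, we may assume $L_jF\leq\frac{m-1}2u^m$. For $\eta>0$, the part of the lateral boundary where $W+F\geq\eta$ is a compact subset of $D^+$, on which $P$ has a positive minimum. Thus $\psi=W+F-\Lambda P\leq\eta$ on the lateral boundary if $\Lambda$ is large. For $\eta$ small, Lemma~\ref{lem:comp} applies with $t_0=0$ and $t_1=T+1$.
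\end{proof}

\begin{prop}\label{prop:basic}
There exist $r_1>0$, $\Lambda>1$ and $\lambda_0\in(0,1)$ such that in $\Ball_{r_1}\times[0,T+1]$
\begin{gather}
|W_y|\leq\Lambda W_t,\qquad W+W_t\leq\Lambda A,\label{b1}\\
A\leq\lambda_0B,\qquad B\leq\Lambda u,\qquad E\geq-\Lambda u\ \text{ in }D^+.\label{b2}
\end{gather}
Moreover $W\leq\Lambda|z|^2u$ in $\Ball_{r_1}\times[0,T]$.
\end{prop}
\begin{proof}
We reduce the radius finitely many times without comment.

Lemma~\ref{lem:dom} with $(F,P,j)=(\pm W_y,W_t,0)$ and $(W+W_t,A,1)$ gives \eqref{b1}. With $(-W_{x_kx_k},W_t,0)$ and \eqref{id2} it gives $W_{x_kx_k}\geq-Cu^m$, hence $W_{yy}\leq Cu$. Since $B(x,y)=\int_0^1W_{yy}(x,\theta y)\,d\theta$ and $u$ increases with $|y|$, we get $B\leq Cu$. For $t\leq T$ we have $W(0,t)=0$ and $z\cdot\nabla W\leq|z|^2B$, which gives the last claim.

To bound $E$, work in the quarter ball $Q=\Ball_r\cap\{\xi>0,y>0\}$ with
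$$
G=\xi yW-W_{\xi y}-\Lambda\,\xi y(B-A).
$$
By \eqref{id1}--\eqref{id3} and $u_\xi u_y\geq0$, we have $L_0G\leq-(m-1)\xi y\,u^m$ in $D^+$. The continuous function $\xi yW-W_{\xi y}$ vanishes wherever $\xi y(B-A)$ does, namely on the flat faces of $Q$ and where $u=0$. Given $\eta>0$, we can therefore choose $\Lambda$ so that $G\leq\eta$ on the spherical face for $t\in[0,T+1]$.

Let $h$ be the bounded harmonic function in $Q$ which equals $1$ on the spherical face and $0$ on the flat faces. The maximum principle gives $G\leq\eta h$. By odd reflection, $h\leq C(r)\,\xi y$ in $Q\cap\Ball_{r/2}$. If $\eta$ is small we can now repeat the proof of Lemma~\ref{lem:comp} in $Q\cap\Ball_{r/2}$ with the barrier $\xi y\phi$, because $L_0(\xi y\phi)=\xi yL_2\phi$. We obtain $G\leq0$ in $Q\cap\Ball_{r/4}$. Hence $E\geq-\Lambda B\geq-Cu$.

Finally $L_2B=-2aE\leq Cu^m$ and $L_2(B-A)=0$. Lemma~\ref{lem:dom} gives $B\leq\Lambda(B-A)$, that is $A\leq\lambda_0B$.
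\end{proof}

\begin{cor}\label{cor:first}
Let $c_1=1/\Lambda$. For $s\geq0$ small,
$$
\{|z|\leq c_1s\}\subset\Hole(t)\subset\{|z|\leq C\sqrt s\}.
$$
In particular $\Hole(T)=\{0\}$.
\end{cor}
\begin{proof}
Integrating the first inequality in \eqref{b1} gives $W(0,y,t)\leq W(0,0,t+\Lambda y)$ for small $y>0$. The right side vanishes if $\Lambda y\leq s$, and \eqref{axis} gives the first inclusion. The second inequality in \eqref{b1} gives $W(\xi e_i,0,t)\geq W(0,0,t+\xi^2/2\Lambda)$, which is positive if $\xi^2>2\Lambda s$. By Proposition~\ref{prop:mono}, all coordinates of a point of $\Hole(t)$ are then at most $\sqrt{2\Lambda s}$ in absolute value.
\end{proof}

\section{Flattening}\label{sec:flat}
The ratio $A/B$ equals $1$ for radial solutions and $0$ for planar ones. We show that a bound $A/B\leq\lambda<1$ improves by a fixed factor at each smaller scale. The reason is the identity
\begin{equation}\label{source}
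L_2\Big(B-\frac A\lambda\Big)=2a(1-\lambda)\frac E\lambda .
\end{equation}
Its right side is essentially nonnegative, and the presence of a hole prevents it from vanishing.

\subsection{Proof of Theorem \ref{th:flat}}
For a given radius $r$ let $S(t)=(r^2/s)^\gamma$. Lemma~\ref{lem:univ} and Proposition~\ref{prop:basic} give, with $C_2$ independent of $r$,
\begin{equation}\label{natural}
u,\ B,\ r^{-2}W\leq C_2S(t)\qquad\text{in }\Ball_r\times[0,T).
\end{equation}

\begin{lem}\label{lem:strict}
For every $\eta_1>0$ there is $\kappa_1>0$ with the following property. Let $r\leq\kappa_1$ and $r\leq\lambda\leq\lambda_0$, and assume $Z:=B-A/\lambda\geq0$ in $\Ball_r\times[0,T)$. Then $Z\geq\kappa_1S(t)$ at every point with $|z|=r/2$, $t<T$ and $W\geq\eta_1r^2S(t)$.
\end{lem}
\begin{proof}
Otherwise there are $r_n\to0$, $\lambda_n\to\lambda\leq\lambda_0$ and points $(z_n,t_n)$ as in the statement at which $Z/S\to0$. By symmetry take $z_n\in[0,\infty)^N$. Rescale as in Remark~\ref{rmk:scale}, with $r=r_n$, $t_*=t_n$ and $\tau=T-t_n$. By \eqref{natural} the rescaled functions are bounded in $\Ball_1\times(-1,\frac12)$. We keep the letters $u,W,B$ for their limits along a subsequence. They inherit the monotonicity properties and the bounds $B\leq\Lambda u$, $W\leq\Lambda|z|^2u$. Also $u(0,t)=0$, and $W(\bar z,0)\geq\eta_1$ at a point with $|\bar z|=\frac12$.

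The functions $\partial_\xi W_n/\lambda_n$ are bounded by $|\xi|B_n$ and solve the linearized equations. So $A_n/\lambda_n$ converges smoothly in $\{u>0\}$ to a function $\hat A$, along a further subsequence. After rescaling, \eqref{b2} reads $E_n\geq-Cr_n^2$. Since $\lambda_n\geq r_n$, we get $\hat A_y/y\geq0$. By \eqref{source}, the limit $Z=B-\hat A\geq0$ satisfies
$$
L_2Z=2a(1-\lambda)\hat A_y/y\geq0\quad\text{in }\{u>0\},\qquad Z(\bar z,0)=0 .
$$
By the strong maximum principle, $Z(\cdot,0)$ vanishes on the component $\mathcal C$ of $\{u(\cdot,0)>0\}$ containing $\bar z$. These are minimum points of $Z$, so $L_2Z\leq0$ there. Hence $B_y=\hat A_y=0$ on $\mathcal C$.

Rotating $\bar z$ towards the $y$ axis increases $u$ and $W$. Thus $W(0,\frac12,0)\geq\eta_1$, and $\mathcal C$ contains the segment $\{0\}\times(y_0,\frac12]$, where $y_0\geq0$ is the largest zero of $u(0,\cdot,0)$. On this segment $B$ is constant, and $B\leq\Lambda u\to0$ as $y\downarrow y_0$. So $W_y=0$ on the segment and $W(0,\frac12,0)=W(0,y_0,0)=0$, a contradiction.
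\end{proof}

\begin{proof}[Proof of Theorem \ref{th:flat}]
Let $\eta_1=2^{-3-2\gamma}\eta_0$, and take $\kappa_1$ from Lemma~\ref{lem:strict}. Set $M=C_2/\kappa_1$, and choose $\eta\in(0,\frac12)$ with $M\eta C_2\leq\eta_1$. Under the hypotheses of that lemma, consider
$$
\psi=W-Mr^2(Z-\eta B).
$$
Let $|z|=r/2$. If $W\geq\eta_1r^2S$, then $W-Mr^2Z\leq0$. Otherwise $W-Mr^2Z\leq\eta_1r^2S$. In both cases
$$
\psi\leq2\eta_1r^2S=\eta_0(r/2)^{2+2\gamma}(T-t)^{-\gamma}.
$$
By \eqref{id3} and \eqref{b2},
$$
L_2(Z-\eta B)=2a\Big(\frac1\lambda-1+\eta\Big)E\geq-\frac C\lambda u^m .
$$
Since $r^2/\lambda\leq r$, we get $L_2\psi\leq-\frac{m-1}2u^m$ as soon as $r\leq r_2$, for some $r_2\leq\min(r_1,\kappa_1,\lambda_0)$ independent of $\lambda$. Lemma~\ref{lem:comp} gives $\psi\leq0$ in $\Ball_{r/4}\times[0,T)$. Therefore
$$
A\leq\lambda B\ \text{ in }\Ball_r\times[0,T)\quad\Longrightarrow\quad A\leq(1-\eta)\lambda B\ \text{ in }\Ball_{r/4}\times[0,T).
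$$
Starting from \eqref{b2}, we iterate with $r=4^{-k}r_2$ and $\lambda=(1-\eta)^k\lambda_0$. The condition $r\leq\lambda$ holds at each step. This proves the theorem, with $4^{-\sigma}=1-\eta$.
\end{proof}

For small $\varrho$ put $\lambda=C_1\varrho^\sigma\leq1$. In $\Ball_\varrho$, the potential is then nondecreasing when we move towards the $y$ axis along an ellipse $y^2+\lambda|x|^2=\mathrm{const}$. Such a motion stays in $\Ball_\varrho$, so
\begin{equation}\label{ellipse}
W(x,y,t)\leq W\Big(0,\sqrt{y^2+C_1\varrho^\sigma|x|^2},\,t\Big)\qquad\text{for }|z|\leq\varrho,\ t\leq T .
\end{equation}

\subsection{Proof of Theorem \ref{th:almost}}
Let $M(r)=r+\max_{|z|\leq r}p(z,T)$. Rescale with $t_*=T$ and $\tau=r^2/M(r)\leq r$. By (F2), for small $r$ the rescaled pressure
$$
p(rz,T+\tau t)/M(r)
$$
is at most $2$ in $\Ball_1\times[-1,0]$. By Theorem~\ref{th:flat} and \eqref{b2}, the rescaled potential satisfies $|\nabla_xW|\leq Cr^\sigma$. Since $u=\D W$, every limit as $r\to0$ is independent of $x$.

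Such a limit solves the one-dimensional equation and vanishes at $(0,0)$. By (F4) its pressure at $t=0$ is at most $C_0|y|$ for $|y|<\frac12$. Consequently
$$
\limsup_{r\to0}\frac{M(\theta r)}{M(r)}\leq(C_0+1)\theta\qquad\text{for every }\theta\in(0,\tfrac12).
$$
Choose $\theta$ with $(C_0+2)\theta\leq\theta^{1-\nu}$ and iterate. This gives $M(r)\leq Cr^{1-\nu}$ for small $r$. We conclude with (F2) and the boundedness of $p$.\qed

\section{The size of the hole}\label{sec:size}
It remains to bound the hole from inside in the $x$ directions, and from outside in the $y$ direction. We do so through the inequalities
$$
(y+R)A\leq W_y,\qquad W_t\leq KW_y .
$$
The first bounds the curvature of the front and the second bounds its speed. Both fail at the points of the plane $y=0$ which are already filled, because $W_y=0$ there. We prove them in a shrinking half ball, and we show at the same time that its flat side stays in the hole.

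\begin{theo}\label{th:size}
There exist $\kappa,s_0>0$ and $K\geq1$ such that the following holds for $0<s\leq s_0$, $|z|\leq\kappa\sqrt s$ and $y\geq0$. We have $W_t\leq KW_y$, and $u=0$ if $y\leq c_1s/2$.
\end{theo}

Let $\nu=\sigma/16$ and let $\ell_0$ be small. Define $s_0=\ell_0^{1+4\nu}$, $t_0=T-s_0$ and, for $0<s\leq s_0$,
$$
\ell=\ell(s)=\ell_0\sqrt{s/s_0},\qquad d=d(s)=s\,\ell^{-2\nu}.
$$
Both $\ell$ and $d$ increase with $s$, and
\begin{equation}\label{param}
\ell^2\leq s\leq\ell^{1+4\nu},\qquad s\leq d\leq\ell^{1+2\nu}.
\end{equation}
In the next subsection the constants $C$ do not depend on $\ell_0$.

\subsection{Estimates in a shrinking half ball}
\begin{lem}\label{lem:thin}
Let $\ell$ be small and $h=\ell^{1+4\nu}$. Then $p\leq C\ell^{1+5\nu/2}$ for $|x|\leq2\ell$, $|y|\leq h$ and $T/2\leq t\leq T$.
\end{lem}
\begin{proof}
Take such a point $z\in[0,\infty)^N$ and let $z^*=z+h(1,\dots,1)$. By monotonicity, $u\geq u(z,t)$ in $\Ball_h(z^*)$. Since $\ell^{2+\sigma}=o(h^2)$, inequality \eqref{ellipse} with $\varrho=4\ell$ gives
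$$
W\leq W(0,5h,t)\leq Ch^{2+(1-\nu)\gamma}\qquad\text{in }\Ball_{2h}(z^*).
$$
Here we used $W\leq\Lambda|z|^2u$ and Theorem~\ref{th:almost}. Testing $\D W=u$ with a cut-off function, we get $u(z,t)\leq Ch^{(1-\nu)\gamma}$. Finally $(1+4\nu)(1-\nu)\geq1+5\nu/2$.
\end{proof}

Denote by $(\mathcal P_t)$ the property
$$
u(x,0,t)=0\quad\text{for }|x|\leq\ell+d .
$$

\begin{lem}\label{lem:local}
Let $\ell_0$ be small, and assume $(\mathcal P_t)$ for $t_0\leq t\leq t_1$, where $t_1<T$. Let $\psi$ be admissible in
$$
\Omega=\{y\geq0,\ |z|\leq\ell+d,\ t_0\leq t\leq t_1\}.
$$
Assume $\psi\leq1$ in $\Omega$, $\psi\leq0$ at time $t_0$, and $L_j\psi\leq-(m-1)u^m$ in $\Omega\cap D^+$, with $j=0$ or $1$. Then $\psi\leq0$ in $\Omega\cap\{|z|\leq\ell\}$.
\end{lem}
\begin{proof}
Let $q=[|z|-\ell]^+/d\in[0,1]$ and $\phi=q^k$, where $\nu(k-2-\gamma)=\gamma+5$. Then
$$
\phi_t\geq\frac{k\ell}{2sd}\,q^{k-1},\qquad 0\leq\D_j\phi\leq\frac C{d^2}\,q^{k-2}.
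$$
So $a\D_j\phi\leq\phi_t$, unless $q\leq Cas/(\ell d)=Ca\ell^{2\nu-1}$. By Theorem~\ref{th:almost}, $a\ell^{2\nu-1}\leq C\ell^\nu$. In the exceptional case we therefore have, using $d\geq\ell^2$ and $a^\gamma=Cu$,
$$
\D_j\phi\leq C\ell^{-4}\big(a\ell^{2\nu-1}\big)^\gamma\ell^{\nu(k-2-\gamma)}\leq C\ell\,u .
$$
In both cases $L_j\phi\geq-\frac{m-1}2u^m$ if $\ell_0$ is small. Hence $L_j(\psi-\phi)<0$ in $\Omega\cap D^+$.

Now $\psi\leq\phi$ at time $t_0$, on $|z|=\ell+d$, and where $u=0$. By $(\mathcal P_t)$ the last set includes the flat side of $\Omega$. The maximum principle gives $\psi\leq\phi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:size}]
\emph{Step 1: the initial time.} Let $\lambda=C_1(3\ell_0)^\sigma$. Since $\lambda\ell_0^2=o(s_0^2)$, inequality \eqref{ellipse} and Corollary~\ref{cor:first} give
\begin{equation}\label{slab0}
\{|x|\leq2\ell_0,\ |y|\leq c_1s_0/2\}\subset\Hole(t_0).
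\end{equation}
In particular $(\mathcal P_{t_0})$ holds. Set $R=c_1s_0/(8\lambda)$. For small $\ell_0$ we have
\begin{equation}\label{R}
R\geq2\ell_0,\qquad \frac{\ell^2}{2R}=\frac{\ell_0^2}{2Rs_0}\,s\leq C\ell_0^{\sigma/2}s\leq\frac{c_1s}2 .
\end{equation}
Define
$$
\psi_1=W+\frac\Lambda R\big((y+R)A-W_y\big),\qquad \psi_2=W+W_t-KW_y .
$$
By \eqref{id1} and \eqref{id3}, both $L_1\psi_1$ and $L_0\psi_2$ are at most $-(m-1)u^m$. In the half ball $\{y\geq0,|z|\leq2\ell_0\}$ we have $\psi_1\leq W+2\Lambda A$ and $\psi_2\leq W+W_t$. These bounds are at most $1$ for $t_0\leq t\leq T$ if $\ell_0$ is small, whatever the value of $K$.

By \eqref{slab0}, at time $t_0$ the density in this half ball is positive only where $y\geq c_1s_0/2$. At such points $W\leq\Lambda A$ and $A\leq\lambda W_y/y$, so
$$
\psi_1\leq\frac\Lambda R\big((y+2R)A-W_y\big)\leq\frac\Lambda R\Big(\lambda-\frac12\Big)W_y\leq0 .
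$$
These points lie in a compact subset of $\{y>0\}$. Apply Lemma~\ref{lem:dom} to $(F,P,j)=(W+W_t,W_y,0)$ in finitely many balls contained in $\{y>0\}$. It provides $K\geq1$, depending on $\ell_0$, such that $\psi_2\leq0$ at time $t_0$.

\emph{Step 2: consequences of $(\mathcal P_t)$.} Assume $(\mathcal P_t)$ on $[t_0,t_1]$. Lemma~\ref{lem:local} gives, on this interval and for each $i$,
$$
(y+R)A\leq W_y,\qquad W_t\leq KW_y\qquad\text{for }|z|\leq\ell,\ y\geq0 .
$$
So $W$ is nondecreasing when we move towards the $y$ axis along a circle centered at $(0,-R)$. This motion decreases $|z|$ and ends at a height at most $y+|x|^2/2R$. With \eqref{R} and Corollary~\ref{cor:first} we obtain
\begin{equation}\label{slab}
\{|z|\leq\ell,\ |y|\leq c_1s/2\}\subset\Hole(t)\qquad\text{for }t_0\leq t\leq t_1 .
\end{equation}

\emph{Step 3: continuation.} For $t\in[t_0,T)$ let $s'=\min\big(s_0,\ s+8sd/\ell\big)$ and $t'=T-s'$. We claim that \eqref{slab} at time $t'$ implies $(\mathcal P_t)$.

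Let $|x|\leq\ell+d$, and let $\Ball$ be the ball of center $(x,0)$ and radius $c_1s/2$. By \eqref{param}, $\Ball\subset\Ball_{\ell+2d}$. If $s'<s_0$, then $\ell(s')=\ell\sqrt{1+8d/\ell}\geq\ell+2d$, so $\Ball\subset\Hole(t')$ by \eqref{slab}. If $s'=s_0$, the same inclusion follows from \eqref{slab0}. By Lemma~\ref{lem:thin}, in $\Ball\times[t',t]$
$$
(t-t')\,p\leq C\,\frac{sd}\ell\,\ell^{1+5\nu/2}=Cs^2\ell^{\nu/2}.
$$
For small $\ell_0$, Corollary~\ref{cor:fsp} gives $u(x,0,t)=0$, as claimed.

Let $t_1$ be the supremum of the times up to which $(\mathcal P_t)$ holds. By continuity of $u$, it holds at $t_1$ if $t_1<T$. In that case $t'\leq t_1$ for all $t$ slightly larger than $t_1$. Step 2 and the claim then contradict the definition of $t_1$. So $t_1=T$, and Step 2 proves the theorem with $\kappa=\ell_0/\sqrt{s_0}$.
\end{proof}

\subsection{Linear growth}
\begin{prop}\label{prop:linear}
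For small $|z|$ and $T/2\leq t\leq T$ we have $p(z,t)\leq C|z|$. Moreover $p(0,y,T)\geq|y|/C$ for small $|y|$.
\end{prop}
\begin{proof}
Let $r$ be small and $t_r=T-r^2/\kappa^2$. At time $t_r$, Theorem~\ref{th:size} and \eqref{b2} give $u^m\leq KyB\leq Cyu$ on the segment $\{0\}\times[0,r]$. By \eqref{axis}, $u(\cdot,t_r)\leq Cr^\gamma$ in $\Ball_r$.

Theorem~\ref{th:almost}, used with the exponent $(m-1)/m$ in place of $\nu$, gives $u^m\leq Cr^\gamma$ in $\Ball_r\times[t_r,T]$. Testing \eqref{PME} with a cut-off function, we find
$$
\int_{\Ball_{r/2}}u(z,T)\,dz\leq Cr^{N+\gamma}+C(T-t_r)\,r^{N-2+\gamma}\leq Cr^{N+\gamma}.
$$
Since $u(x,y,T)\geq u(0,r/4,T)$ for $y\geq r/4$, we get $p(0,r/4,T)\leq Cr$. The upper bound follows from \eqref{axis} and (F2).

For the lower bound, recall that $\Ball_r\subset\Hole(T-r/c_1)$. From that time until $T$ we have $p\leq2p(0,r,T)$ in $\Ball_r$. As $\Hole(T)=\{0\}$, Corollary~\ref{cor:fsp} forces $2p(0,r,T)\,r/c_1>c_0r^2$.
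\end{proof}

\begin{proof}[Proof of part 1 of Main Theorem \ref{main}]
The first inclusion is contained in Theorem~\ref{th:size}. For the second, let $b=b(t)$, which tends to $0$ as $t\uparrow T$. By \eqref{axis}, $\Ball_b\subset\Hole(t)$, and by Proposition~\ref{prop:linear}, $p\leq Cb$ in $\Ball_b\times[t,T]$. Since $\Hole(T)=\{0\}$, Corollary~\ref{cor:fsp} forces $Cbs>c_0b^2$. Thus $b\leq Cs$. Every point of $\Hole(t)$ satisfies $|y|\leq b$ by monotonicity, and $|x|^2\leq Cs$ by Corollary~\ref{cor:first}.
\end{proof}

\section{Behavior at the focusing point}\label{sec:profile}
We now use the Lipschitz scaling
$$
u^r(z,t)=r^{-\gamma}u(rz,T+rt),\qquad W^r(z,t)=r^{-2-\gamma}W(rz,T+rt),
$$
which leaves the ratio $W_t/W_y$ unchanged. In the rescaled variables $s=-t$. By Proposition~\ref{prop:linear} the rescaled pressure is at most $C|z|$. Let $(\bar u,\bar W)$ be any limit on $\R^N\times(-\infty,0]$ along a sequence $r\to0$. It is independent of $x$ by Theorem~\ref{th:flat}. By Corollary~\ref{cor:first}, Theorem~\ref{th:size} and Proposition~\ref{prop:linear},
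$$
\bar u=0\ \text{ for }|y|\leq c_1s,\qquad \bar W_t\leq K\bar W_y\ \text{ for }y,s>0,\qquad \bar u(y,0)>0\ \text{ for }y\neq0 .
$$
The last two properties imply that $\bar u$ and $\bar W_y$ are positive for $y>Ks>0$.

To identify the limit we show that $W_t/W_y$ converges at the focusing point. In the original variables, let
$$
\mathcal R_r=\{y\geq0,\ 0<s\leq r,\ |z|\leq4K\sqrt{rs}\}.
$$
For small $r$, Theorem~\ref{th:size} applies in $\mathcal R_r$. Let $K^+(r)$ and $K^-(r)$ be the supremum and infimum of $W_t/W_y$ in $\mathcal R_r\cap D^+$. They lie in $[c_1,K]$.

\begin{prop}\label{prop:speed}
As $r\to0$, $K^+(r)$ and $K^-(r)$ converge to the same limit $c>0$.
\end{prop}
\begin{proof}
The oscillation $\omega(r)=K^+(r)-K^-(r)$ is nondecreasing in $r$. It suffices to find $\theta,\eta\in(0,1)$ such that $\omega(\theta r)\leq(1-\eta)\omega(r)$ for small $r$. Assume $\omega(r)>0$. We rescale, so that $\mathcal R_r$ becomes $\mathcal R_1$, and we drop the superscript $r$. The functions
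$$
\frac{K^+W_y-W_t}\omega,\qquad \frac{W_t-K^-W_y}\omega
$$
are nonnegative in $\mathcal R_1$, solve $L_0Z=0$, and add up to $W_y$. Let $Z$ be one of them which is at least $W_y/2$ at the point $X_0$ given by $x=0$, $y=3K/2$, $s=3/4$. Put $\ell=c_1\sqrt s/4$ and
$$
\Omega=\{y\geq0,\ |z|\leq2\ell,\ 0<s\leq1/4\}\subset\mathcal R_1 .
$$
The density vanishes on the flat side of $\Omega$ and on its initial section $s=1/4$. Also $W,W_y\leq C_3$ in $\Omega$, with $C_3$ independent of $r$.

\emph{A lower bound away from the free boundary.} For each $\eps>0$ there is $c_\eps>0$ such that, for small $r$, $Z\geq c_\eps$ at all points of $\Omega$ with $s\geq\eps$ and $W\geq\eps$.

If not, we obtain a limit $\bar Z\geq0$ along a sequence $r\to0$. It solves the linearized equation in the part of the interior of $\mathcal R_1$ where $\bar u>0$. It is positive at $X_0$ and vanishes at a later point of this set. Within this set, we can join $X_0$ to that point by following the line $x=0$, $y=2Ks$ and then a segment at constant time. This contradicts the strong maximum principle.

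\emph{A barrier.} Let $q=[|z|/\ell-1]^+$, $k=5+\gamma$ and $\phi=\eta_2\,q^k/\ell$. Then $\phi_t\geq k\eta_2q^{k-1}/(2s\ell)$ and $\D\phi\leq C\eta_2q^{k-2}\ell^{-3}$. Since $s/\ell^2$ is constant, $a\D\phi\leq\phi_t$ unless $q\leq Ca$. In that case
$$
\D\phi\leq C\eta_2\ell^{-3}a^{3+\gamma}\leq C\eta_2u,
$$
because $a\leq C\ell$ in $\Omega$. We fix $\eta_2$, independent of $r$, so that $L_0\phi\geq-\frac{m-1}2u^m$.

\emph{Conclusion.} Choose $\eps\leq\eta_2/2$ so small that $\eta_2/\ell\geq C_3+\eps$ for $s\leq\eps$. Set $M=C_3/c_\eps$, take $\eta\in(0,1)$ with $M\eta C_3\leq\eps$, and let
$$
\psi=W-M(Z-\eta W_y).
$$
In $\Omega$ we have $\psi\leq2\eps$ for $s\geq\eps$, and $\psi\leq C_3+\eps$ for all $s$. So $\psi\leq\eta_2/\ell=\phi$ on $|z|=2\ell$. As $L_0(\psi-\phi)<0$ where $u>0$, the maximum principle gives $\psi\leq\phi$ in $\Omega$.

Hence $Z\geq\eta W_y$ for $y\geq0$, $|z|\leq\ell$ and $s\leq1/4$. This set contains $\mathcal R_\theta$ with $\theta=(c_1/16K)^2$. In $\mathcal R_\theta$, one of the bounds $K^\pm$ is thus improved by $\eta\,\omega$.
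\end{proof}

\begin{proof}[Proof of parts 2 and 3 of Main Theorem \ref{main}]
By Proposition~\ref{prop:speed}, every limit satisfies $\bar W_t=c\bar W_y$ for $y,s>0$. So $\bar W$ and $\bar u$ depend only on $y+ct$ in this region. They are positive exactly where $y+ct>0$.

Differentiating $\bar u^m=c\bar W_y$ in $y$ gives $(\bar u^m)_y=c\bar u$. This says that the limit pressure has slope $c$ wherever it is positive. Being even in $y$, it equals $c\,[\,|y|+ct\,]^+$. The limit is unique, so the whole family converges, which is part 3.

Part 3 implies $\limsup_{t\uparrow T}b(t)/s\leq c$. Conversely let $0<c'<c$. For small $s$ we have $W_t\geq c'W_y$ on the segment $x=0$, $0\leq y\leq c's$. Integrating along a line of speed $c'$ gives $W(0,c's,t)\leq W(0,0,T)=0$. Hence $b(t)\geq c's$, which completes part 2.
\end{proof}

\end{document}
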